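\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sgc}{\mathrm{sgc}}
\newcommand{\SG}{\mathrm{SGCC}}
\newcommand{\ds}[1]{\langle #1\rangle}

\title{The Complexity of Strong Shift Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Two shifts of finite type are conjugate exactly when their matrices are strong shift equivalent. We show that, for irreducible matrices written in binary, this can be decided in quantum polynomial time. The problem lies in NP, it lies in coNP under the generalized Riemann hypothesis, and it is at least as hard as the principal ideal problem. In contrast, the equivalence itself can be exponentially large. There are conjugate mixing shifts, given by graphs with $O(n)$ edges, for which every strong shift equivalence passes through a matrix with at least $2^n$ rows. Already for positive $6\times6$ matrices, the size of the intermediate matrices is unbounded.
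\end{abstract}
\maketitle

A shift of finite type is the space of biinfinite paths in a finite graph, together with the shift map \cite{LM}. The central problem of the subject is to recognize when two graphs give conjugate shifts. Williams \cite{Wi} showed that this happens exactly when their adjacency matrices are \emph{strong shift equivalent} (SSE), that is, joined by a chain of steps $RS\to SR$ with $R,S$ nonnegative integer matrices.

The weaker relation of shift equivalence is decidable \cite{KR88}. Kim and Roush \cite{KR99} separated the two relations for primitive matrices, using the sign-gyration invariants of \cite{KRW}. They used the invariant of order $2$, and remarked that those of higher order soon become impossible to compute. Decidability of conjugacy for mixing shifts has very recently been announced \cite{Dec}. The complexity results we know of concern conjugacies with a prescribed window size \cite{SF}.

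In practice, one looks for a chain by computer. Jeandel \cite{Je} settled Ashley's example and several of Baker's examples by exploring matrices of bounded size. One pair of $2\times2$ matrices required 23 billion intermediate matrices. This raises two questions: how hard is the problem, and how far can such a search go?

We answer both for irreducible matrices. The problem reduces in polynomial time to three standard problems of computational number theory. It therefore has an efficient quantum algorithm, and conjugacy always has a short proof. That proof cannot in general be a chain, because chains may need matrices of exponential size.

We recall the necessary background, state the theorems, and describe the algorithm. The longer proofs are in the appendices.

\section{Background}

\subsection{Definitions}
An \emph{elementary equivalence} from $A$ to $B$ over a semiring is a pair $(R,S)$ with $A=RS$ and $B=SR$. A chain of these is an SSE. The semiring is $\Z_+$ unless we say otherwise.

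The \emph{dimension module} of an $n\times n$ matrix is $G_A=\Z[t]^n/\Z[t]^n(I-tA)$. Over a subring $\OO$ of $\Q$, the pair $(R,S)$ induces the isomorphism $x\mapsto xR$ from $G_A\otimes\OO$ to $G_B\otimes\OO$, and every isomorphism is induced by a chain \cite{Wa90}. If $A$ is primitive, with Perron eigenvalue $\lambda$ and positive right eigenvector $w$, then $x\mapsto x(1/\lambda)w$ is a functional on $G_A$. An isomorphism is \emph{positive} if it respects these functionals up to a positive factor. We always assume $\lambda>1$.

A \emph{graph} is a square matrix $M$ over $t\Z_+[t]$, a term $t^a$ being an edge of length $a$. If $\deg M\le d$, its \emph{expansion} is the ordinary graph with vertices $(j,l)$, $0\le l<d$, with one edge $(j,l)\to(j,l-1)$ for $l\geq1$, and with one edge $(i,0)\to(j,a-1)$ for each term $t^a$ of $M_{ij}$. Its dimension module is the cokernel of $I-M$. Inequalities between polynomials or series are coefficientwise.

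\subsection{Necessary conditions}\label{sec:nec}
A \emph{matching} from $A$ to $B$ is a shift-commuting bijection $\phi$ between their periodic points. Order the edges lexicographically, choose the least point in each orbit of length $m$, and list these points in increasing order, as $x_i$ for $A$ and $y_i$ for $B$. If $\phi(x_i)=\sigma^{n_i}y_{\pi_m(i)}$, put
\[
\SG_m(\phi)=\sum_i n_i+\frac m2\sum_{j\ge1,\ 2^j\mid m}\mathrm{parity}(\pi_{m/2^j})\in\Z/m .
\]

\begin{theorem}[\cite{KRW}, {\cite[\S\S4--6]{KR99}}]\label{thm:krw}
Let $\OO\subset\Q$ be a ring in which no prime $p\le2m$ is invertible. Every isomorphism $\theta$ between dimension modules of matrices over $\OO$ has an invariant $\sgc_m(\theta)\in\Z/m$ such that:
\begin{itemize}
\item[(a)] it is additive under composition;
\item[(b)] if $\theta$ is induced by $(R,S)$, it depends only on $R,S$ modulo $m(2m)!$;
\item[(c)] if $\theta$ is induced by a conjugacy $\phi$, it equals $\SG_m(\phi)$.
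\end{itemize}
\end{theorem}

Let $A,B$ be primitive, of size at most $n$, with $\det(I-tA)=\det(I-tB)$. Put $N_0=2n^2+2$. There is an orbit of every length $m\ge N_0$. Indeed, take a shortest cycle $c$ and an edge $e$ outside it. By Wielandt's bound there is a closed path $c^ju$ of length $m$ with $e$ in $u$ and $|u|\le n^2+1$. It has no period at most $m/2$, since $c^j$ avoids $e$.

Let $T$ be the quotient of $\bigoplus_{m<N_0}\Z/m$ by the values of $\SG$ on the matchings from $A$ to itself. These values are generated by those of rotations of one orbit and transpositions of two orbits, so $T$ is easily computed from the traces of the powers of $A$. Define
\[
\omega(\theta)=\bigl(\sgc_m(\theta)-\SG_m(\phi)\bigr)_{m<N_0}\in T,
\]
where $\phi$ is any matching from $A$ to $B$. This is additive. An isomorphism induced by a conjugacy is positive and has $\omega=0$.

\subsection{Number-theoretic problems}\label{sec:oracles}
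We use three problems as oracles:
\begin{itemize}
\item factoring integers;
\item discrete logarithms in finite fields;
\item finding generators of the group of $S$-units of a number field, for a given finite set $S$ of primes.
\end{itemize}
In the third, each generator is written as a product $\prod c_i^{k_i}$ with binary exponents, of polynomial total size. All three have quantum polynomial time algorithms: see \cite{Sh} for the first two, and \cite[Theorem 1]{BS}, which builds on \cite{EHKS}, for the third. The degree of the field is not fixed.

\section{Results}

\subsection{Deciding strong shift equivalence}

\begin{theorem}\label{thm:main}
Strong shift equivalence of irreducible nonnegative integer matrices, of arbitrary size and written in binary, is decided by a Las Vegas algorithm in expected polynomial time with the oracles of Section~\ref{sec:oracles}. The problem belongs to $\mathrm{BQP}$ and to $\mathrm{NP}$. Under the generalized Riemann hypothesis it also belongs to $\mathrm{coNP}$.
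\end{theorem}

Some number theory is unavoidable.

\begin{proposition}\label{prop:hard}
Deciding whether an ideal in the ring of integers of a number field is principal reduces in polynomial time to two instances of SSE for positive matrices.
\end{proposition}

\subsection{The size of a strong shift equivalence}

\begin{theorem}\label{thm:lower}
There are positive $6\times6$ integer matrices $A,B$, an integer $q\geq 2$ and a constant $c>0$ with the following property. For every positive multiple $k$ of $q$ and every $\ell\ge1$, the expansions of
\[
ktI+t^\ell A\qquad\text{and}\qquad ktI+t^\ell B
\]
are primitive matrices of size $6\ell$ and are SSE. Every SSE between them, even over $\R_+$, contains a matrix of size at least $ck^\ell$ and has at least $ck^\ell-6\ell$ steps.
\end{theorem}

For $\ell=1$, the $6\times6$ matrices $kI+A$ and $kI+B$ need intermediate matrices of size $ck$. For fixed $k$, we get graphs with $6\ell+O(1)$ edges that need exponential size. So a search as in \cite{Je}, whichever elementary equivalences it uses as moves, must in the worst case go through matrices of exponential size.

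\subsection{The obstruction}
The algorithm relies on two facts about $\omega$. The first removes the computational difficulty noted in \cite[\S8]{KR99}.

\begin{theorem}\label{thm:compute}
Let $\OO\subset\Q$ be the localization of $\Z$ at a given finite set of primes that includes all primes up to $2N_0$. Given $A$, $B$ and an isomorphism $\theta:G_A\otimes\OO\to G_B\otimes\OO$ as a rational matrix, one can compute $\omega(\theta)$ in deterministic polynomial time.
\end{theorem}

\begin{theorem}\label{thm:criterion}
Primitive matrices $A$ and $B$ are SSE if and only if there is a positive isomorphism $\theta:G_A\to G_B$ with $\omega(\theta)=0$.
\end{theorem}

If there are orbits of every length, then $T=0$, and one of $\pm\theta$ is positive. In particular Baker's matrices, which are positive and similar over $\Z$, are SSE for every value of the parameter.

The text of \cite{Dec} was not available to us, and it may well contain a form of Theorem~\ref{thm:criterion}. We claim no priority for this criterion or for decidability. We prove it in Appendix~\ref{app:criterion}, so nothing here depends on \cite{Dec}.

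\section{The algorithm}

An irreducible shift of period $p$ is determined up to conjugacy by $p$ and by the conjugacy class of a primitive block of $A^p$. So assume that $A$ and $B$ are primitive.

An isomorphism $G_A\to G_B$ may have exponentially many digits, so we never write one down. We compute isomorphisms at finitely many primes and then test whether they can be glued. This strategy is familiar from the integral similarity problem \cite{BHJ}. Here the modules need not be finitely generated over $\Z$, and we must also carry $\omega$.

\subsection{Reduction to number fields}
Let $A_0$ be the restriction of $A$ to the lattice $\Z^nA^n\cong\Z^d$. It is nonsingular, and $G_A\cong\bigcup_j\Z^dA_0^{-j}\subset\Q^d$. Define $B_0$ likewise. If $A_0$ and $B_0$ are not similar over $\Q$, the answer is no. Otherwise fix a positive rational similarity $\theta_0$. Every isomorphism has the form $g\theta_0$ with $g\in E^\times$, where $E$ is the algebra of rational matrices commuting with $A_0$.

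Compute the primary decomposition $\Q^d\cong\bigoplus_j(\Q[x]/f_j^{e_j})^{d_j}$, with $f_j$ irreducible and the pairs $(f_j,e_j)$ distinct. Put $F_j=\Q[x]/f_j$ and $C=\prod F_j$, and let $\Z_C$ be the maximal order of $C$. The quotient of $E$ by its radical is $\prod M_{d_j}(F_j)$, so determinants give a homomorphism
\[
\nu:E^\times\to C^\times .
\]
Its kernel is an extension of $\prod SL_{d_j}(F_j)$ by a unipotent group, and hence satisfies strong approximation \cite[Chapter 7]{PR}. As $\lambda$ is simple, $g\theta_0$ is positive exactly when $\nu(g)$ is positive at the real place $x\mapsto\lambda$.

Hensel's lemma embeds $F_j$ in $\Q[x]/f_j^{e_j}$. Acting on one summand for each $j$ gives a nonunital algebra map $\iota:C\to E$, and $s(c)=1+\iota(c-1)$ is a multiplicative section of $\nu$.

Let $b$ be a common denominator of $\theta_0^{\pm1}$ and $\iota(\Z_C)$, and put $Q=((2N_0)!\,b)^2|\det A_0|$. Let $\Sigma$ be the set of primes dividing $Q$, and $\OO$ the ring of rationals with denominator prime to $Q$. Put $\Gamma=\mathrm{Aut}(G_A\otimes\OO)$ and $C_1=1+Q(\Z_C\otimes\OO)$, and consider
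\[
\psi=(\nu,\omega):\Gamma\to D=(C^\times/C_1)\times T .
\]
The abelian group $D$ is finitely generated.

Suppose $h\in E\cap M_d(\OO)$ and $h\equiv I \pmod{Q/b}$. Then $h\in\Gamma$. Also $\omega(h)=0$, by Theorem~\ref{thm:krw}(b) applied to $(h,h^{-1}A_0)$ and $(I,A_0)$. This covers all $h\in s(C_1)$. If $h\equiv I\pmod Q$, then $\psi(h)=0$.

\begin{lemma}\label{lem:glue}
Suppose that $g_1\theta_0$ is an isomorphism over $\OO$. Then $A$ and $B$ are SSE if and only if there is a $\Sigma$-unit $c\in C^\times$, positive at $\lambda$, such that
\begin{equation}\label{eq:test}
(c,0)\in\bigl(\nu(g_1),\omega(g_1\theta_0)\bigr)+\psi(\Gamma)\quad\text{in }D.
\end{equation}
\end{lemma}

\begin{proof}
If $g\theta_0$ comes from a conjugacy, then $g\in\Gamma g_1$, and $g\in GL_d(\Z_p)$ for $p\notin\Sigma$. Take $c=\nu(g)$.

Conversely, \eqref{eq:test} gives $g\in\Gamma g_1$ with $\omega(g\theta_0)=0$ and $\nu(g)\in cC_1$. Multiplying by an element of $s(C_1)$, we get $\nu(g)=c$. By strong approximation there is $h\in\ker\nu$ with $h\equiv I\pmod Q$ at the primes of $\Sigma$, and $h\in GL_d(\Z_p)s(c)g^{-1}$ at all other primes. At those primes $s(c)\in GL_d(\Z_p)$. So $hg\theta_0$ is an isomorphism at every prime, hence an isomorphism $G_A\to G_B$. It is positive and has $\omega=0$. Apply Theorem~\ref{thm:criterion}.
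\end{proof}

\subsection{The local computations}
Let $p\in\Sigma$, $E_p=E\otimes\Q_p$ and $\Lambda_p=E_p\cap M_d(\Z_p)$. Hensel's lemma gives, to any precision, the idempotent $\pi\in\Z_p[A_0]$ such that $A_0$ is invertible on $\Z_p^d\pi$ and topologically nilpotent on $\Z_p^d(1-\pi)$. Then
\[
G_A\otimes\Z_p=\Z_p^d\pi\oplus\Q_p^d(1-\pi),
\]
with automorphism group $\Gamma_p=(\pi\Lambda_p)^\times\times((1-\pi)E_p)^\times$.

All the $p$-adic matrices below, and their inverses, have polynomially bounded denominators (in bit size). The Chinese remainder theorem therefore replaces any family $(g_p)_{p\in\Sigma}$ of them by one $g\in E$ of polynomial size with $gg_p^{-1}\equiv I\pmod Q$ for all $p\in\Sigma$.

\emph{Finding $g_1$.} The second summands for $A$ and $B$ are identified by $\theta_0$. The homomorphisms between the first summands form a $\pi\Lambda_p$-module, found by linear algebra. If these summands are isomorphic, the module is free of rank one, and any element that generates it modulo $p$ is an isomorphism. A generator of a cyclic module over a finite algebra can be found in polynomial time \cite{CIK}. We look for one and test it. If this fails at some $p$, the answer is no. Otherwise we obtain $g_1$.

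\emph{Generating $\psi(\Gamma)$.} The group $\Gamma$ is dense in $\prod_{p\in\Sigma}\Gamma_p$, and $\psi$ extends continuously with the same image. We treat the two factors of each $\Gamma_p$ in turn.

On $(\pi\Lambda_p)^\times$, the map $\psi$ factors through the units of the finite ring $\pi\Lambda_p/Q$. Its radical and simple factors can be computed \cite{Ro}. Its units are generated by the elements $1+x$, with $x$ running over additive generators of the powers of the radical, together with lifts of elementary and diagonal generators for the simple factors; see also \cite{Ho}.

On $((1-\pi)E_p)^\times$, the kernel of $\nu$ is generated by unipotent one-parameter groups. These are divisible, so they vanish in $D$. It remains to take the elements $s(c)$. Here $c$ runs over uniformizers, and generators of the units modulo $Q$, in those completions of $C$ above $p$ where $x$ is not a unit.

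\begin{proof}[Proof of Theorem~\ref{thm:main}]
Factoring gives $\Z_C$, the set $\Sigma$, the primes above it, and primitive roots in the finite fields that occur. Discrete logarithms then give a presentation of $C^\times/C_1\cong\Z^a\times(\Z_C/Q)^\times$, where $a$ is the number of primes above $\Sigma$, and the coordinates of any given element. By Theorem~\ref{thm:compute}, we can evaluate $\omega(g_1\theta_0)$, and $\psi$ on the polynomially many generators found above.

The third oracle gives generators $\prod c_i^{k_i}$ of the $\Sigma$-units. Their images in $C^\times/C_1$ and their signs at $\lambda$ are computed from those of the $c_i$. Lemma~\ref{lem:glue} is now a subgroup membership test in $D\times\{\pm1\}$, solved by a Hermite normal form. This proves the first assertion and membership in BQP.

For NP, guess the random choices and the oracle answers. Factorizations and logarithms can be checked. So can the fact that $\prod c_i^{k_i}$ is a $\Sigma$-unit, using factorizations of the ideals $(c_i)$. We need not check that these units generate, since a smaller subgroup cannot make the test succeed wrongly.

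For coNP we must check it, and we follow Thiel \cite{Th}. Enlarge $Q$ so that $\Sigma$ contains all primes below $12\log^2|\mathrm{disc}\,F_j|$. Under the hypothesis, the primes above $\Sigma$ generate the class group \cite{Ba90}. The $\Sigma$-regulator of $F_j$ is then $hR\prod_{\mathfrak p}\log N\mathfrak p$, where $h$ and $R$ are the class number and regulator. Moreover $hR$ can be approximated within ten percent in polynomial time \cite{Ba95}. The verifier computes the roots of unity and the regulator of a proposed basis, and checks that the index is less than $2$.
\end{proof}

\subsection{Hardness}
\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Let $\mathfrak a$ be a nonzero ideal of $\Z_F$, where $F=\Q(\alpha)$ with $\alpha$ integral. For $j=2,3$, let $X_j$ and $Y_j$ be the unimodular matrices of multiplication by $x$ on $\mathfrak a[x]/(x^j-\alpha x-1)$ and $\Z_F[x]/(x^j-\alpha x-1)$. If $\mathfrak a$ is principal, they are similar over $\Z$. Conversely, a similarity commutes with $\alpha=x^{j-1}-x^{-1}$, so $\mathfrak a^{\oplus j}$ is free and $\mathfrak a^j$ is principal. If this holds for $j=2$ and $j=3$, then $\mathfrak a$ is principal.

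Now let $X,Y\in GL_d(\Z)$. Let $R$ have columns $e_i-e_{d+1}$ and $S$ have rows $e_i-e_{d+2}$, for $i\le d$. Let $J$ be the all-ones matrix of size $d+2$. For large $k$, the matrix $kJ+RXS$ is positive, and it is elementary equivalent over $\Z$ to $(k(d+2))\oplus X$. By Theorem~\ref{thm:criterion}, it is SSE to $kJ+RYS$ exactly when $X$ and $Y$ are similar over $\Z$.
\end{proof}

\section{Conclusion}
We do not know whether the exponential lower bound of Theorem~\ref{thm:lower} is matched by an exponential upper bound. The theorem also leaves open Jeandel's conjecture \cite{Je} on the corank of the intermediate matrices. Finally, the reducible case contains graph isomorphism, through the partial order of the components. Extending Theorem~\ref{thm:main} to it would thus put graph isomorphism in BQP.

\appendix

\section{Computing the obstruction}

Wagoner \cite{Wa00} introduced an obstruction to SSE with values in $K_2$ of the dual numbers, and an appendix to that paper identifies it with $\sgc_2$. We need such an identification in all orders.

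\subsection{Moves}
Write $P=I-M$ for a graph $M$. We pad $M$ freely with \emph{unused} indices, whose rows and columns vanish. Let $e_{ij}(p)$ be the elementary matrices. Besides renumbering, we use three moves, in which $k$ is unused.
\begin{itemize}
\item \emph{Pushing.} Replace $P$ by $e_{ij}(p)P$ or $Pe_{ij}(p)$, with $p\ge0$, provided that the result is a graph. This concatenates edges from $i$ to $j$ with the following or preceding edges, one edge at a time, in order of length.
\item \emph{Splitting.} For $0\le z\le M_{ii}$, the out-splitting is $e_{ik}(-1)Pe_{ki}(-z)e_{ik}(1)$. It subtracts $z$ from $M_{ii}$, copies column $i$ to column $k$, and sets $M_{ki}=M_{kk}=z$. The in-splitting is the transposed move.
\item \emph{Subdividing.} For $xy\le M_{ii}$, with $x,y\ge0$ divisible by $t$, take $e_{ik}(-x)Pe_{ki}(-y)$. This routes the loops $xy$ through $k$.
\end{itemize}
Each move $P\mapsto UPV$ is a conjugacy that recodes paths in place and induces $x\mapsto xV$ on cokernels \cite{BW}. A vertex without loops can be \emph{eliminated}, that is, made unused, by pushing.

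An elementary equivalence $(R,S)$ over any ring is also realized by elementary matrices, since $\left(\begin{smallmatrix}I&-R\\-tS&I\end{smallmatrix}\right)$ reduces both to $(I-tRS)\oplus I$ and to $I\oplus(I-tSR)$.

\subsection{Steinberg groups}
For a commutative ring $R$ and $n\ge5$, let $\St_n(R)$ be the Steinberg group, with generators $x_{ij}(a)$. The matrix of a word $u$ is written $U$. The words with trivial matrix form a central subgroup $K_2(n,R)$ \cite{vdK77}. We drop $n$ for the stable groups, and use the standard rules of \cite[\S\S5, 9]{Mi}. In particular, unitriangular groups lift isomorphically, and if a word $g$ avoids the index $k$, then
\begin{equation}\label{eq:conj}
gx_{ik}(a)g^{-1}=\textstyle\prod_l x_{lk}(G_{li}a),\qquad gx_{kj}(a)g^{-1}=\prod_l x_{kl}(a(G^{-1})_{jl}).
\end{equation}
The kernel of $\St_n(R)\to\St_n(R/I)$ is normally generated by the $x_{ij}(a)$ with $a\in I$. Since $x_{ij}(t^{2N}a)=[x_{ik}(t^N),x_{kj}(t^Na)]$, formula \eqref{eq:conj} gives the following well-known fact.

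\begin{lemma}\label{lem:level}
An element of $\St_n(R)$ that is trivial modulo $t^{2N}$ is, in $\St_{n+1}(R)$, a word with parameters in $t^NR$.
\end{lemma}

If $w=1-ab$ is a unit, the Dennis--Stein symbol is
\begin{equation}\label{eq:ds}
\ds{a,b}=x_{ji}(-b/w)x_{ij}(-a)x_{ji}(b)x_{ij}(a/w)h_{ij}(w)^{-1},
\end{equation}
where $h_{ij}(w)$ is the standard lift of $\mathrm{diag}(w,w^{-1})$. It satisfies \cite[III.5.11]{We13}
\[
\ds{a,b}=\ds{b,a}^{-1},\quad \ds{a,b}\ds{a,c}=\ds{a,b+c-abc},\quad \ds{a,bc}=\ds{ab,c}\ds{ac,b},
\]
and the Steinberg symbol $\{u,v\}$ equals $\ds{u,(1-v)/u}$. Put $\epsilon_m=\ds{t^{m-1},t}$. Modulo any power of $t$, these relations give $\ds{a,t^j}=\ds{at^{j-1},t}^j$, $\epsilon_m^m=1$, and
\begin{equation}\label{eq:prod}
\ds{z/t,t}=\textstyle\prod_m\epsilon_m^{k_m}\qquad\text{if}\quad 1-z=\prod_m(1-t^m)^{k_m}.
\end{equation}
For $\OO\subset\Q$, the kernel of $K_2(\OO[t]/t^N)\to K_2(\OO)$ is an $\OO$-module \cite{We82}, so exponents in $\OO$ make sense.

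\begin{lemma}\label{lem:word}
Every element of $K_2(\OO[t]/t^N)$ equals $\prod_{m\le N}\epsilon_m^{k_m}$ modulo $K_2(\OO)$, with $k_m\in\Z$. Such exponents can be found in time polynomial in $N$ and the size of a word for the element.
\end{lemma}

\begin{proof}
Rewrite the word as $y_1\cdots y_l$ in the generators $x_{i,i\pm1}$. Let $\bar y_j$ be $y_j$ at $t=0$, and put $z_0=1$ and $z_j=\bar y_j^{-1}z_{j-1}y_j$. The matrix of $z_j$ is congruent to $I$ modulo $t$. We keep $z_j$ in the form
\[
(\text{symbols})\,(\text{lower unitriangular})\,\textstyle\prod_i h_{i,i+1}(d_i)\,(\text{upper unitriangular}).
\]
If $y_j=x_{i+1,i}(c)$, then $\bar y_j^{-1}$ is absorbed on the left. Write the upper factor as $x_{i,i+1}(b)u'$, where $u'$ has zero $(i,i+1)$ entry and $b\in(t)$. Conjugation by $y_j$ keeps $u'$ upper unitriangular. Exchange $x_{i,i+1}(b)$ and $y_j$ by \eqref{eq:ds}, and collect the diagonal terms at the cost of Steinberg symbols. The case $y_j=x_{i,i+1}(c)$ is symmetric. The entries that occur come from minors of partial products, so they have polynomial size. In the end, $z_l$ is a product of symbols $\ds{a,b}^{\pm1}$ with $b\in(t)$.

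For the group law $b+b'-abb'$, the ideal $(t)$ is a free $\OO$-module on $t,\dots,t^{N-1}$. The coordinates $n_j$ of $b$ solve the triangular linear system
\[
\textstyle\sum_jn_j\log(1-at^j)/a=\log(1-ab)/a,
\]
where the divisions are formal. Then $\ds{a,b}=\prod_j\ds{at^{j-1},t}^{jn_j}$, and \eqref{eq:prod} applies.
\end{proof}

\subsection{The class of an equivalence}
Pairs of words $\gamma=(u,v)$ act on the right on matrices, by $P\mapsto UPV$. Let $P$ have size $n$, padded with an identity matrix. The \emph{trivial pairs} for $P$ are the products of three kinds of pairs:
\begin{itemize}
\item the lifts of $U^{-1}=\left(\begin{smallmatrix}I&PY\\0&I\end{smallmatrix}\right)$, $V=\left(\begin{smallmatrix}I&Y\\0&I\end{smallmatrix}\right)$;
\item the lifts of $U^{-1}=\left(\begin{smallmatrix}I&0\\Y&I\end{smallmatrix}\right)$, $V=\left(\begin{smallmatrix}I&0\\YP&I\end{smallmatrix}\right)$;
\item the pairs $(g^{-1},g)$, with $g$ a word on indices greater than $n$.
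\end{itemize}
They fix $P$ and act as the identity on its cokernel. Their parameters are arbitrary, so they lift along surjective ring maps.

\begin{lemma}\label{lem:stab}
Suppose that $\det P$ is not a zero divisor, that $(u,v)$ fixes $P$, and that $V=I+XP$. Then, stably, $(u,v)=\tau\cdot(k,1)$ with $\tau$ trivial and $k\in K_2(R)$.
\end{lemma}

\begin{proof}
We have $U^{-1}=I+PX$, and
\[
\begin{pmatrix}I&-X\\0&I\end{pmatrix}\begin{pmatrix}V&0\\0&I\end{pmatrix}\begin{pmatrix}I&0\\P&I\end{pmatrix}
=\begin{pmatrix}I&0\\P&I\end{pmatrix}\begin{pmatrix}I&0\\0&U^{-1}\end{pmatrix}\begin{pmatrix}I&-X\\0&I\end{pmatrix}.
\]
So some trivial pair has the same $V$, and hence the same $U$. The two pairs differ by $(k_1,k_2)\in K_2(R)^2$. The central element $k_2$ can be written on indices greater than $n$, so $(k_2^{-1},k_2)$ is trivial.
\end{proof}

Now let $R=\OO[t]/t^N$ and $P\equiv I\pmod t$. Place $(\det P)^{-1}$ at a reserved index $\infty$, and lift the resulting matrix to $\delta\in\St(R)$. For a pair that fixes $P$, put
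\[
\kappa(u,v)=u\delta v\delta^{-1}\in K_2(R).
\]
This is a homomorphism. It does not depend on $\delta$, and is unchanged when $P$ and the pair are transported by another pair. It vanishes on trivial pairs by \eqref{eq:conj}, so it equals the element $k$ of Lemma~\ref{lem:stab}.

Suppose $M_{jj}=xy$. The \emph{transfer by $x$} subdivides all these loops with a new vertex $k$, and then eliminates $j$. For an isolated vertex $j$ and $w=1-xy$, its effect on $\delta$ is
\begin{equation}\label{eq:transfer}
x_{kj}(y)x_{jk}(-x)\,h_{j\infty}(w)\,x_{kj}(-y)x_{jk}(x)=\ds{y,x}\,c(w)\,h_{k\infty}(w),
\end{equation}
where $c(w)\in K_2(R)$ depends only on $w$. To check this, move $h_{j\infty}(w)$ to the right and compare with \eqref{eq:ds} for $\ds{x,-y/w}=\ds{y,x}$. On cokernels the transfer is multiplication by $x$.

For a single loop $t^m$, follow the transfer by $t$ with the inverse of the same word for $x=1$. This gives a pair with $\kappa=\epsilon_m$, which acts on the cokernel as the rotation of the cycle by one step.

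\begin{lemma}\label{lem:link}
Assume that no prime up to $2N$ is invertible in $\OO$. Let $M\equiv M'\pmod{t^{2N}}$ be graphs, and let $\phi_0$ be the evident identification of their orbits of length less than $N$. Suppose that a pair $\gamma$ over $\OO[t]$ takes $I-M$ to $I-M'$ and induces $\theta$. If $\kappa(\gamma)=\prod\epsilon_m^{k_m}$ in $K_2(\OO[t]/t^{2N})/K_2(\OO)$, then
\[
\sgc_m(\theta)=\SG_m(\phi_0)\pm k_m\qquad(m<N),
\]
with a sign that depends only on conventions.
\end{lemma}

\begin{proof}
Add to both graphs disjoint cycles of lengths $2,\dots,2N$, numbered last. This changes neither $\kappa$ nor $\SG(\phi_0)$. It does not change $\sgc$ either: this is clear for nonnegative $(R,S)$, and follows in general from Theorem~\ref{thm:krw}(b). Composing with rotations of these cycles reduces us to the case where all $k_m$ vanish.

By Lemma~\ref{lem:stab}, we can then multiply $\gamma$ by a trivial pair and by an element of $K_2(\OO)$, without changing $\theta$, so that both of its words are trivial modulo $t^{2N}$. By Lemma~\ref{lem:level}, $\theta$ is induced by a sequence of multiplications by matrices $e_{ij}(ct^a)$ with $a\ge N$ and $c\in\OO$.

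Expand all the matrices in this sequence with one large degree bound, allowing coefficients in $\OO$. Then $\SG_m(\phi_0)=0$. Each multiplication is induced by a chain between the expansions, whose entries are integer polynomials in $c$ and the coefficients. Indeed, the expansion acts on polynomial rows by $x\mapsto(x-x(0)P)/t$. So a right multiplication by $V$ is the similarity $x\mapsto xV$, once the added paths are given suitable lengths. A left multiplication is the transposed case. To change the lengths of the paths, or to attach them to sources instead of targets, one only splits, amalgamates, and slides coefficients along paths.

By Theorem~\ref{thm:krw}(b), in each step we may therefore replace $c$, and the coefficients of degree at least $N$, by congruent positive integers. Choose them so that the $(i,j)$ entry contains $ct^a$. The step is now a push, which fixes the orbits of length less than $N$ and their lexicographic lists. Hence its $\sgc_m$ is zero.
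\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compute}]
Invariant lattices $L_1\subset L_2$ with $L_2A\subset L_1$ give an elementary equivalence. Thus the lattices $\Z^nA^j$ give a chain from $A$ to $A_0$, and similarly for $B$. Let $L=\OO^d$ and $L'=\OO^d\theta^{-1}$. The modules $(L+L')/L$ and $(L+L')/L'$ have polynomial length, and $A_0$ is nilpotent on them. So the lattices $L+L'A_0^j$ and $L'+LA_0^j$, with Hermite bases, give a chain of polynomial size inducing $\theta$. Convert it into a pair of words.

Put $N=N_0$. We bring $tA$ and $tB$ to congruent graphs modulo $t^{2N}$ by polynomially many moves, recording everything only modulo $t^{2N}$. Gaussian elimination, with truncated multipliers $M_{ij}/(1-M_{jj})$ and their transposed versions, consists of pushes and makes both graphs diagonal. Splitting off $ct^m$ from a diagonal entry $y$ and eliminating again replaces $y$ by the two entries $ct^m$ and $(y-ct^m)/(1-ct^m)$.

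Suppose that the original vertices have no loops shorter than $m$, and that the entries split off so far agree. The determinants agree, so the original vertices carry the same total number of loops of length $m$ on both sides. These two partitions of one integer have a common refinement with at most $2n$ parts. Split these parts off, and continue up to $m=2N-1$. All coefficients are bounded by numbers of paths of length less than $2N$.

The moves are conjugacies, so they do not affect $\omega$. Lemmas~\ref{lem:word} and~\ref{lem:link} now compute it.
\end{proof}

\section{Proof of the criterion}\label{app:criterion}

For $0<r<1$, let $\BB$ be the Banach ring of integer power series with $\|\sum a_mt^m\|=\sum|a_m|r^m<\infty$. A series of small norm is divisible by a high power of $t$. We allow graphs and moves over $\BB$. A nonnegative series is \emph{aperiodic} if the degrees of its terms are coprime.

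We will move $tA$ and $tB$ to the same graph over $\BB$, truncate the moves, and show that the two resulting finite graphs are conjugate. The idea of proving equivalence locally goes back to the path methods of \cite{BKR}.

\subsection{Small relations}

\begin{lemma}\label{lem:small}
Let $k\in K_2(n,\BB)$ be trivial in $K_2(\Z[t]/t^N)$ for all $N$. For every $\eta>0$, the element $k$ is a product, in $\St_{n+1}(\BB)$, of words that have trivial matrix, parameters of norm at most $\eta$, and length bounded in terms of $n$.
\end{lemma}

\begin{proof}
Implied constants depend only on $n$ and $r$. Take $N$ large. By injective stability for one-dimensional noetherian rings \cite{vdK76}, $k$ is trivial in $\St_n(\Z[t]/t^{2N})$. By Lemma~\ref{lem:level}, it is a word with parameters in $t^N\BB$. Cutting them into sums, we may assume they have norm at most $r^N$. Let $g_0=I,g_1,\dots,g_l=I$ be the partial products.

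Take a fine subdivision $0=s_0<\dots<s_J=1$, and consider the grid of real matrices $g_i(s_jt)$. Neighbours $g,g'$ satisfy $\|g^{-1}g'-I\|=O(r^N)$. For each $g$ in the grid, choose $X=\sum_{m\ge N}X_mt^m$ degree by degree, with entries of $X_m$ in $[0,1)$, so that $g(I+X)$ is integral. Then divide its first column by its determinant, which is $1+O(r^N)$. This gives a grid in $SL_{n+1}(\BB)$ with the same boundary. Ratios of neighbours are still $I+O(r^N)$ and congruent to $I$ modulo $t^N$.

By Gaussian elimination, each ratio is the matrix of a word of bounded length with parameters $O(r^{N/2})$. For the diagonal part, use the first four letters of \eqref{eq:ds} with $a=t^{\lfloor N/2\rfloor}$. Put these words on the interior edges, the given letters on the side $s=1$, and empty words on the other three sides. Each square gives a central element, and their product is $k$.
\end{proof}

\subsection{Nearby graphs}
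An \emph{$\eta$-chain about $L$} is a sequence of integer polynomial matrices within $\eta$ of $L$, each obtained from the previous one by a left or right multiplication by some $e_{ij}(\pm t^m)$ with $r^m\le\eta$. No positivity is required.

\begin{lemma}\label{lem:local}
Let $L=I-M$, where $M$ is a graph over $\BB$ with at least three vertices and $M_{0j}\ne0\ne M_{j0}$ for all $j$. Suppose $0\le g\le M_{00}$ and $g\neq M_{00}$, for an aperiodic polynomial $g$ with $g(r)\ge1$. Then, for small $\eta$, two polynomial graphs joined by an $\eta$-chain about $L$ are conjugate.
\end{lemma}

\begin{proof}
Choose a monomial $c_j\le M_{j0}$ for each $j\ne0$. With a new index $*$, put
\[
\Phi(P)=W(P\oplus1)e_{*0}(-1),\qquad W=\textstyle\prod_{j\neq0}e_{j0}(c_j)\cdot e_{*0}(1)e_{0*}(-g).
\]
On graphs near $L$, this is an in-splitting followed by pushes. Column $*$ of $I-\Phi(P)$ is a fixed vector $\xi$, with $\xi_0=\xi_*=g$ and $\xi_j=c_jg$. Row $*$ of $I-\Phi(L)$ has no zero entry.

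Call a polynomial matrix $I-H$ \emph{admissible} if it is close enough to $\Phi(L)$ and column $*$ of $H$ is at least $\xi$. We attach a conjugacy class to each admissible matrix, and show that it is constant along the chain.

\emph{Step 1: the class of an admissible matrix.} A \emph{correction} of $I-H$ is a graph of the form $(I-H)\prod_je_{*j}(q_j)$, with $q_j\in\Z[t]$. Its entries outside column $*$ are $H_{ij}+H_{i*}q_j$ and $H_{*j}-q_j+H_{**}q_j$.

Let $r_0\le r$ be the positive solution of $g(r_0)=1$. By the renewal theorem, the $m$-th coefficient of $1/(1-g)$ is at most $r_0^{-m}$, and is asymptotic to a positive multiple of it. So $H_{*j}/(1-g)$ is nonnegative, with coefficients at least $cr_0^{-m}$ for $m\ge m_0$, where $c>0$ and $m_0$ are uniform near $\Phi(L)$. Let $q_j$ be its truncation at a degree far above $\deg H$. Then $H_{*j}-q_j+gq_j\ge0$. The negative coefficients of $H_{ij}$ have high degree $m$ and are small compared with $r_0^{-m}$, so $H_{ij}+\xi_iq_j\ge0$. Thus corrections exist.

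All corrections are conjugate. Indeed, pushing in row $*$ takes each of them to the one where $q_j$ is the truncation of $H_{*j}/(1-H_{**})$ at a given large degree.

\emph{Step 2: one multiplication.} Suppose that two admissible matrices differ by a small factor $e_{ij}(t^m)$, on the left, or on the right with $j\ne*$. We claim that their classes agree.

If $j\ne*$, apply Step 1 with $t^m$ subtracted from $H_{ij}$. This gives a correction containing that edge, and pushing the edge gives a correction of the second matrix. If $j=*$, multiply any correction on the left. The result is again a graph, because its column $*$ is at least $\xi$ and its other entries have increased.

\emph{Step 3: lifting the chain.} It remains to write each step of $\Phi$ of the chain as boundedly many steps of this kind. A right factor $e_{ij}(p)$ becomes $e_{ij}(p)$, together with $e_{*j}(p)$ if $i=0$. These do not change column $*$.

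For a left factor we may assume $p=t^m$, by reversing the step. It becomes $I+pvw$, with a column $v$ and a row $w$ given by
\[
v=\begin{cases}e_i&i\ne0,\\ e_0+e_*+\sum_lc_le_l&i=0,\end{cases}\qquad
w=\begin{cases}e_j-c_je_0&j\ne0,\\ e_0+ge_*-ge_0&j=0.\end{cases}
\]
Here $wv=0$, and $w$ annihilates column $*$ of $\Phi(P)$. If $i\ne0$, add the terms of $pw$ to row $i$ in the order written. The entry $H_{i*}$ never falls below its initial value, and returns to it.

If $i=0$, choose $l\notin\{0,j,*\}$ and write $v=v'+c_le_l$. The factor $I+pc_le_lw$ is treated as before. Write $p=p_1p_2$ with monomials of nearly equal degrees, and put $Y=I+p_1v'e_l^T$ and $Z=I+p_2e_lw$. Then
\[
I+pv'w=Y^{-1}Z^{-1}YZ.
\]
Since $v'\ge0$, the factor $Y$ increases column $*$ of $H$, and $Y^{-1}$ brings it back. Since $wv'=0$, the factors $Z^{\pm1}$ leave this column unchanged, and we perform their positive term first. So all intermediate matrices are admissible when $\eta$ is small.
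\end{proof}

\subsection{A common graph}
A \emph{star} is a graph with a vertex $0$, the \emph{hub}, whose other vertices, the \emph{leaves}, have no edges between them. Each leaf $j$ must have nonzero loops $y_j=M_{jj}$, and $M_{0j}\ne0\ne M_{j0}$.

Let $\theta$ be positive with $\omega(\theta)=0$, and let $\gamma_\theta$ be a pair over $\Z[t]$ that takes $I-tA$ to $I-tB$ and induces $\theta$. Put $f=\det(I-tA)$ and $\rho=1/\lambda$. Let $w$ be the Perron vector of $A$.

\begin{lemma}\label{lem:star}
There are $r\in(\rho,1)$ and sequences of moves $\gamma_A,\gamma_B$ over $\BB$, taking $tA$ and $tB$ to the same star $M$, such that:
\begin{itemize}
\item[(i)] $\rho$ is the only zero of $f$ in $|t|\le r$, $M_{00}(r)>1$, and $M_{00}$ has terms in all large degrees;
\item[(ii)] the pair $\gamma=\gamma_\theta\gamma_B\gamma_A^{-1}=(u,v)$ satisfies $V(\rho)w=w$;
\item[(iii)] $\kappa(\gamma)$ lies in $K_2(\Z)$ modulo every power of $t$.
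\end{itemize}
\end{lemma}

\begin{proof}
All series below converge beyond $\rho$, and all leaves have $y_j(\rho)<1$. We choose $r$ at the end. The method of removing loops one at a time is borrowed from \cite{BBG}.

\emph{Making a star.} Eliminate vertices without loops until none is left, and choose a hub. Pushing edges of the hub along paths connects it directly, in both directions, to every vertex. No connection is lost, since every vertex has a loop. Gaussian elimination among the other vertices then consists of pushes, only increases these connections, and yields a star. Its series $a$ of first returns to the hub satisfies
\[
a=M_{00}+\sum_j\frac{M_{0j}M_{j0}}{1-y_j},\qquad 1-a=\frac f{\prod_j(1-y_j)},\qquad a(\rho)=1 .
\]
We use two operations on stars.

\emph{Trimming} replaces $M_{0j}$ by any monomial $t^K$ that occurs in $M_{0j}/(1-y_j)$. It is the push that adds $(M_{0j}-t^K)/(1-y_j)$ times row $j$ to row $0$. We trim $M_{j0}$ in the same way. Trimming increases $M_{00}$, and can bring it as close to $a$ as we wish.

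\emph{Detaching} $z$ from $i$, for $0\le z\le M_{ii}$ with $z\neq0,M_{ii}$, splits off $z$ and then makes a star again, with the new vertex as first pivot. The new leaf has loops $z$. If $i$ is a leaf, its loops become $(y_i-z)/(1-z)$. If $i$ is the hub, the old leaves keep their loops, and $M_{00}$ loses at most $z$. In that case an in-splitting divides the old entries $M_{0j}$ by $1-z$, and an out-splitting does the same to the $M_{j0}$.

Transport $w$ along $\gamma_A$ and along $\gamma_\theta\gamma_B$, by $w\mapsto V(\rho)^{-1}w$. Its hub coordinate changes only when $z$ is detached from the hub by out-splitting, and it is then multiplied by $1-z(\rho)$. We use in-splittings unless we say otherwise. As $\theta$ is positive, the two hub coordinates are positive. Let $1-s\in(0,1]$ be the ratio of the smaller to the larger.

Choose $1<\mu_0<\mu<\lambda$ such that the leaves of both initial stars have $O(\mu_0^m)$ orbits of length $m$. Fix a large $N\ge N_0$. Since $\omega(\theta)=0$ and there are orbits of all lengths from $N_0$ on, some matching $\phi$ has $\SG_m(\phi)=\sgc_m(\theta)$ for all $m<N$.

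\emph{Step 1: the short orbits.} Detach loops of length less than $N$ one at a time, shortest first, trimming when needed. We stop when every orbit of length less than $N$ is a leaf with a single loop. Transfers by powers of $t$ move the base points of these loops. So we may assume that $\phi$ is the evident identification of these leaves.

The other leaves have $O(\mu_0^m)$ loops of length $m$ in total, uniformly in $N$, and none shorter than $N$. For $N\le m<2N$, the coefficient $a_m$ counts the remaining orbits of length $m$, so $a_m\sim\lambda^m/m$.

\emph{Step 2: a supply of loops.} Put $g=\sum_{N\le m<2N}\lceil\mu^m\rceil t^m$. After trimming, $M_{00}\ge3g$. On both sides, detach $g$ as a leaf $k$, and add $g/(1-g)$ times column $k$ to column $0$. Now
\[
M_{00}\ge g/(1-g)\ge h:=\textstyle\sum_{m\ge N}\lfloor\mu^m\rfloor t^m ,
\]
and $h(\rho)<1-s$ because $N$ is large. From now on we take only $O(\mu_0^m)$ loops of each length $m\geq N$ from the supply $h$, so it is never exhausted.

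Use it to detach from each hub copies of the other leaves left by Step 1 on the opposite side. Both stars now have the same leaves, hence the same series $a$.

\emph{Step 3: the Perron vector.} Skip this step if $s=0$. Let $h'\le h$ be the part of the supply still unused on both sides. Then $(a-h')(\rho)>s$, so there is a polynomial $0\le z_0\le a-h'$ with $0<s-z_0(\rho)\le\rho^N$. The greedy expansion in base $\lambda$ gives $z_1\le h'$, with coefficients at most $\lambda$, such that $(z_0+z_1)(\rho)=s$. Trim until $M_{00}\ge z_0+h'$. Detach $z_0+z_1$, by out-splitting on the side with the larger hub coordinate and by in-splitting on the other. The hub coordinates now agree.

\emph{Step 4: the connections.} On both sides, detach $t^N+t^{N+1}$ from the hub twice, once by each kind of splitting. Then all the series $M_{0j}/(1-y_j)$ and $M_{j0}/(1-y_j)$ have terms in every large degree. Trim all connections to the same $t^K$. The two stars are now equal, since $f$ determines $M_{00}$. The kernel at $\rho$ is one-dimensional, so (ii) holds.

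\emph{Step 5: the long orbits.} By Lemma~\ref{lem:word} and compactness, there are $k_m\in\Z/m$ with $\kappa(\gamma)=\prod\epsilon_m^{k_m}$ modulo $K_2(\Z)$ and every power of $t$. Apply Lemma~\ref{lem:link} to truncations of our moves, as described after this proof. By the choice of $\phi$, we get $k_m=0$ for $m<N$.

On both sides, detach from the hub a series $z=\sum_{m\ge N}z_mt^m$ with $1\le z_m\le m$, as a leaf $j$. Transfer it to a new index $k$, by $t$ on one side and by $t^2$ on the other. As $z$ is aperiodic, trimming makes the stars equal again.

To find the change in $\kappa$, write the lift of the star before the transfer as $n\delta_0h_{j\infty}(1-z)n'$. Here $\delta_0$ avoids $j$ and $k$, while $n$ and $n'$ lie in the unipotent groups that add rows and columns $j,k$ to the others. All the letters we used lie in these groups, except the four letters of \eqref{eq:transfer}. Those four normalize these groups and commute with $\delta_0$. The final unipotent factors are determined by the final star. So $\kappa(\gamma)$ is multiplied by
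\[
\bigl(\ds{z/t^2,t^2}\ds{z/t,t}^{-1}\bigr)^{\pm1}=\ds{z/t,t}^{\pm1}.
\]
In \eqref{eq:prod}, the exponent of $\epsilon_m$ is $z_m$ plus a function of the earlier coefficients. We can therefore choose the $z_m$ recursively so that (iii) holds.

Finally, choose $r$ close to $\rho$, so that all parameters lie in $\BB$, all $y_j(r)<1$, and $f$ has no other zero in the disc. Since $a(r)>1$, trimming both sides in the same way gives (i).
\end{proof}

These moves can be \emph{truncated}. Perform them on polynomial graphs, cutting each parameter at a high degree, below which the current graph agrees with the exact one. In a transfer, use the current entries instead, so that the old vertex becomes exactly unused. The truncated moves are legal: below the cut the coefficients are the exact ones, and above it nothing is subtracted. As the cuts tend to infinity, the parameters and the graphs converge in norm.

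\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Necessity was noted in Section~\ref{sec:nec}. For sufficiency, apply Lemma~\ref{lem:star} and put $P=I-tA$. The columns of $\mathrm{adj}\,P(\rho)$ are multiples of $w$. So $(V-I)\,\mathrm{adj}\,P$ vanishes at $\rho$, the only zero of $f$ in the disc, which is simple. It follows that the integer series $(V-I)P^{-1}$ has entries in $\BB$.

By Lemma~\ref{lem:stab}, $\gamma=\tau\cdot(k,1)$ with $\tau$ trivial and $k\in K_2(\BB)$. After changing $\gamma_\theta$ by an element of $K_2(\Z)$, the element $k$ satisfies the hypothesis of Lemma~\ref{lem:small}. Fix a size $n'$ large enough for these identities and for that lemma.

Choose $g$ as in Lemma~\ref{lem:local}, using (i). On both sides, subdivide other loops of the hub so that all $n'$ indices are used. This does not change $\gamma$. Call the resulting matrix $L$. In $\St_{n'}(\BB)^2$ we have
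\begin{equation}\label{eq:final}
\gamma_A^{-1}\tau^{-1}\gamma_\theta\gamma_B=(k,1).
\end{equation}

Let $\mathcal R$ be the ring of sequences of integer polynomials that converge in $\BB$, and $\mathcal I$ the ideal of null sequences. Then $\mathcal R/\mathcal I=\BB$. Every element of $\mathcal I$ is a product of two elements of $\mathcal I$, as one sees by factoring out powers of $t$. Writing $x_{ij}(ab)=[x_{il}(a),x_{lj}(b)]$, we see that the $x_{ij}(\mathcal I)$ generate a normal subgroup. It is thus the kernel of $\St_{n'}(\mathcal R)\to\St_{n'}(\BB)$.

Lift $\gamma_A$ and $\gamma_B$ to $\mathcal R$ by truncation, and lift $\tau$ to a trivial pair. We get polynomial graphs $P_K\to L$ and $P'_K\to L$, conjugate to $A$ and $B$. The lifted left side of \eqref{eq:final} takes $P_K$ to $P'_K$.

Write $k$ as in Lemma~\ref{lem:small} with very small parameters, and lift these words too. The two lifted sides of \eqref{eq:final} differ by words with parameters in $\mathcal I$. For large $K$, we thus pass from $P_K$ to $P'_K$ by small elementary matrices, with all partial products close to $I$. Cutting the parameters into monomials gives an $\eta$-chain about $L$, with $\eta$ as small as we wish. Lemma~\ref{lem:local} completes the proof.
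\end{proof}

\section{Proof of the lower bound}

A \emph{rate matrix} is a real matrix with nonnegative off-diagonal entries and zero row sums. We show that a chain of small matrices behaves like a continuous deformation of rate matrices, and we choose endpoints that no deformation joins.

\subsection{The matrices}
Let $\Pi_n$ be the $n\times n$ matrix with all entries $1/n$. Take rational matrices $X_1,X_2,X_3$ of sizes $3,3,5$, with zero row and column sums, and with nonzero eigenvalues $\{\pm i\}$, $\{\pm2i\}$ and $\{\pm i,\pm2i\}$. For a small rational $\varepsilon>0$, the matrices $Q_j=\Pi-I+\varepsilon X_j$ are rate matrices. Both $Q=Q_1\oplus Q_2$ and $Q'=Q_3\oplus(0)$ have the spectrum
\[
\mathcal Z=\{0,0,\alpha,\bar\alpha,\beta,\bar\beta\},\qquad \alpha=-1+\varepsilon i,\quad\beta=-1+2\varepsilon i.
\]
For a small rational $\eta>0$, add $\eta(\Pi_6-I)$ to both, and call the results $Q_\eta$ and $Q'_\eta$. They have the same simple spectrum, so they are similar over some $\Z[1/q_0]$. Put
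\[
A=s(2I+Q_\eta),\qquad B=s(2I+Q'_\eta),
\]
where $s$ is an integer that makes all entries positive multiples of $q_0$. Let $q\ge10s$ be a multiple of $q_0$.

If $q\mid k$, then $q_0$ is invertible on the dimension modules of the two graphs in Theorem~\ref{thm:lower}, so these modules are isomorphic. The graphs are primitive and have orbits of every length. By Theorem~\ref{thm:criterion}, they are SSE.

Their eigenvalues are the roots of $z^{\ell-1}(z-k)=s(2+\zeta)$, for $\zeta$ in the spectrum of $Q_\eta$. By Rouch\'e's theorem, each $\zeta$ gives $\ell-1$ roots in the unit disc and one root $z_\zeta$ near $k$. The Perron eigenvalue is $z_0$. With $h=sk^{-\ell}$,
\begin{equation}\label{eq:roots}
z_\zeta/z_0=1+h(\zeta+o(1))\qquad\text{as }k^\ell\to\infty .
\end{equation}

\subsection{Limits of stochastic matrices}
Here matrices act on columns, with the supremum norm. Pairs $(W_j,L_j)$ of a normed space and an operator \emph{converge} to $(W,L)$ if there are isomorphisms $T_j:W_j\to W$ with $\|T_j^{\pm1}\|\to1$ and $T_jL_jT_j^{-1}\to L$.

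\begin{lemma}\label{lem:limit}
Let $P_j$ be stochastic matrices with minimal polynomials of degree $d_j$, and let $h_j>0$ satisfy $h_jd_j\to0$. Suppose that $P_j$ has six eigenvalues $1+h_j\zeta$, where the six numbers $\zeta$ tend to $\mathcal Z$, and that its other eigenvalues have modulus at most $1/2$. Let $W_j$ be the real spectral subspace of these six eigenvalues, and let $L_j=(P_j-I)/h_j$ on $W_j$. Then a subsequence of $(W_j,L_j)$ converges to $(\ell_\infty^6,L)$, where $L$ is a rate matrix with spectrum $\mathcal Z$.
\end{lemma}

\begin{proof}
By compactness, we may assume that $W_j$ converges to a normed space $W$, and the constant vector $\mathbf 1$ to a vector $e$. We may also assume that the contractions $U_j=P_j^{m_j}|_{W_j}$, with $m_j=\lfloor1/h_j\rfloor$, converge to an operator $U$. With principal branches, $L_j=(U_j^{1/m_j}-I)/h_j$, so $L_j\to L=\log U$. For $s\ge0$, the operator $e^{sL}$ is a limit of powers of $P_j$. It is therefore a contraction fixing $e$.

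Let $\mu_1,\dots,\mu_{d_j}$ be the roots of the minimal polynomial of $P_j$. Then
\[
(z-P_j)^{-1}=\sum_{i=1}^{d_j}\frac{\prod_{l<i}(P_j-\mu_l)}{\prod_{l\le i}(z-\mu_l)},
\]
which has norm at most $16^{d_j}$ on the circle $|z|=3/4$. Let $E_j$ be the spectral projection onto $W_j$. Cauchy's formula gives
\[
\|P_j^n(I-E_j)\|\le(3/4)^n16^{d_j}.
\]
Choose $n=n_j$ with $n_j/d_j\to\infty$ and $h_jn_j\to0$. Then $\|P_j^{n_j}E_j\|\le1+o(1)$, while $P_j^{n_j}|_{W_j}\to I$. Hence $\|E_j\|\to1$.

So $W$ has projection constant $1$. By Nachbin's theorem \cite{Na}, it is isometric to $\ell^6_\infty$. The identity $\max_\pm\|e\pm x\|=1+\|x\|$ passes to the limit, so all coordinates of $e$ are $\pm1$, and we may take $e=\mathbf 1$. A contraction of $\ell_\infty^6$ fixing $\mathbf 1$ is stochastic. Thus $L$ is a rate matrix.
\end{proof}

Let $L$ be an operator on a normed space with spectrum near $\mathcal Z$. Let $W_0$ be the spectral subspace of the two eigenvalues near $0$. Let $X$ be the union of the unit balls of the two invariant planes that belong to $\alpha$ and $\beta$. The quantity
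\[
F(W,L)=\min_{x\in W_0,\ \|x\|=1}\ \max_{y\in X}\|x+y\|
\]
is continuous under convergence.

Consider a rate matrix with spectrum $\mathcal Z$. Each irreducible block has a simple real Perron eigenvalue, which must be $0$. So there are exactly two blocks, and each has zero row sums. The matrix is therefore block diagonal, and $W_0$ consists of the vectors constant on each block. If $\alpha$ and $\beta$ belong to different blocks, as for $Q$, then $F=2$. If they belong to the same block, as for $Q'$, then $F=1$: take for $x$ the indicator of the other block.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
In a chain over $\R_+$, delete the vertices that lie on no biinfinite path. This leaves a chain of primitive matrices with the same endpoints and length. One step raises the degree of the minimal polynomial by at most one. So it suffices to show that, for some $\eta$ and $c>0$, every such chain contains a matrix whose minimal polynomial has degree at least $ck^\ell$.

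Suppose not. Then there are $\eta_j\to0$, parameters $k_j,\ell_j$, and chains whose minimal polynomials have degree at most $d_j$, with $h_jd_j\to0$. For each $j$ we may take $k_j^{\ell_j}$ as large as we like. Divide the matrices by the Perron eigenvalue and conjugate by the diagonal matrices of their Perron vectors. All the matrices, and all the factors $R,S$, become stochastic. By \eqref{eq:roots}, Lemma~\ref{lem:limit} applies to any choice of one matrix from each chain.

For the first matrix of a chain, the eigenvector for $z_\zeta/z_0$ has the value $(z_0/z_\zeta)^lx_\zeta(i)$ at the vertex $(i,l)$, where $Q_\eta x_\zeta=\zeta x_\zeta$. Since $\ell h\to0$, these pairs $(W_j,L_j)$ converge to $(\ell_\infty^6,Q)$. In the same way, the last matrices give $(\ell_\infty^6,Q')$. So, for large $j$, the chain has consecutive matrices $P_j=R_jS_j$ and $P'_j=S_jR_j$ with
\[
F(W_j,L_j)\ge\tfrac32>F(W'_j,L'_j).
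\]
The map $S_j:W_j\to W'_j$ intertwines $L_j$ and $L'_j$, and $\|P_jx\|\le\|S_jx\|\le\|x\|$. Along the subsequence given by Lemma~\ref{lem:limit}, we have $P_j|_{W_j}\to I$. So both sequences converge to the same rate matrix, for which $F=3/2$. But a rate matrix with spectrum $\mathcal Z$ has $F\in\{1,2\}$, a contradiction.
\end{proof}

\end{document}
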